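\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\theoremstyle{remark}
\newtheorem*{rk}{Remark}
\newcommand{\Bord}{\mathbf{Bord}}
\newcommand{\Cob}{\mathbf{Cob}}
\newcommand{\Surf}{\mathbf{Surf}}
\newcommand{\Vect}{\mathbf{Vect}}
\newcommand{\sVect}{\mathbf{sVect}}
\newcommand{\V}{\mathcal V}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\X}{\mathcal X}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\pic}{\mathrm{pic}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
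\newcommand{\uEnd}{\underline{\mathrm{End}}}
\newcommand{\val}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}

\title[3D TQFTs with any tangential structure]{Once-extended 3D TQFTs with any tangential structure are Reshetikhin--Turaev theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify simple once-extended 3-dimensional TQFTs with an arbitrary tangential structure, valued in linear categories or supercategories. Up to invertible theories, they correspond to non-degenerate braided fusion (super)categories with a suitable equivariant structure and vanishing anomaly. Each of them arises from a generalised Reshetikhin--Turaev construction. This covers framed, spin, pin, unoriented and equivariant theories. In the framed case there is no anomaly and no ribbon structure is needed: each non-degenerate braided fusion category underlies exactly $6$ theories, and each slightly degenerate one exactly $24$. The proofs use neither a presentation of the bordism bicategory nor the cobordism hypothesis.
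\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Reshetikhin and Turaev \cite{RT} associate a 3-dimensional topological quantum field theory (TQFT) to a modular tensor category. For oriented theories which extend to circles there is a converse. Bartlett, Douglas, Schommer-Pries and Vicary \cite{BDSV} classify such theories by modular tensor categories, given a presentation of the bordism bicategory. Lim \cite{Lim} removes the dependence on that presentation and shows that every such theory is a Reshetikhin--Turaev theory.

Many theories of interest are not oriented theories. Fermionic theories depend on a spin structure and take values in super vector spaces. Theories with time-reversal symmetry are defined on non-orientable manifolds, theories with an internal symmetry on manifolds with a principal bundle, and the basic theories in the cobordism hypothesis on framed manifolds. In this paper we construct and classify the theories in all of these cases at once.

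Fix a tangential structure $\xi:\X\to BO(3)$ with $\X$ connected, and let $\Bord^\xi$ be the bordism category of $\xi$-manifolds of dimensions $1$, $2$ and $3$. Let $\V$ be $\Vect$ or $\sVect$, and let $\T$ be the bicategory of finite semisimple $\V$-module categories. A \emph{$\xi$-theory} is a symmetric monoidal functor $Z:\Bord^\xi\to\T$. It is \emph{simple} if it sends the boundary of the 3-ball to $\C$.

The algebraic input is a \emph{modular $\xi$-category} (Definition \ref{def:modular}). This is a braided fusion category with symmetric centre $\V$, together with the equivariance needed to place it on $\xi$-surfaces, subject to one condition on the 2-sphere. Let $\pic$ be the spectrum of invertible objects of $\T$, and let $b^\xi$ be the connective cover of $\Sigma^2MT\xi$, where $MT\xi$ is the Madsen--Tillmann spectrum.

\begin{thmA}[Theorem \ref{thm:RT}]\label{A}
Each modular $\xi$-category $A$ determines an extension $\Bord^\xi_A\to\Bord^\xi$ by $\pic$ and a symmetric monoidal functor
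$$RT_A:\Bord^\xi_A\to\T.$$
The extension is classified by an \emph{anomaly} $\alpha_A\in[b^\xi,\Sigma\pic]$.
\end{thmA}

This extension takes the place of the signature extension in the oriented case. Our main result says that the construction produces every simple theory.

\begin{thmA}[Theorem \ref{thm:classify}]\label{B}
Every simple $\xi$-theory is equivalent to $RT_A\circ s$, for a modular $\xi$-category $A$ which is unique up to equivalence and a splitting $s$ of $\Bord^\xi_A$. This gives a bijection between
\begin{enumerate}
\item simple $\xi$-theories, up to equivalence and tensoring with invertible theories, and
\item modular $\xi$-categories $A$ with $\alpha_A=0$, up to equivalence.
\end{enumerate}
\end{thmA}

For the usual tangential structures, a modular $\xi$-category is a braided fusion category with symmetric centre $\V$ and the following additional data (Proposition \ref{prop:examples}).
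\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l}
Tangential structure & Additional data\\ \hline
framing or spin structure & none\\
orientation & a ribbon structure\\
none (unoriented) & a ribbon structure and a time-reversal symmetry\\
pin$^\pm$ structure & a time-reversal symmetry\\
any of these, with a $G$-bundle & the above, and an action of $G$
\end{tabular}
\end{center}

For framings we also determine the anomaly and the invertible theories. Recall that a braided fusion category is \emph{slightly degenerate} if its symmetric centre is $\sVect$.

\begin{thmA}[Theorem \ref{thm:framed}]\label{C}
Evaluation on the bounding circle defines the following surjections on equivalence classes.
\begin{enumerate}
\item For $\V=\Vect$, a $6$-to-$1$ map from simple framed theories to non-degenerate braided fusion categories.
\item For $\V=\sVect$, a $24$-to-$1$ map from simple framed theories to slightly degenerate braided fusion categories.
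\end{enumerate}
In both cases, a theory is determined by its braided category and its value on $S^3$ with the Lie framing.
\end{thmA}

We do not treat non-simple theories, and we do not compute $\alpha_A$ for general $\xi$. For $\V=\sVect$, we show that it is detected by a character of $\pi_1MT\xi$ (Proposition \ref{prop:super}).

\subsection{Constructing theories with tangential structure}

Several cases have been studied before. Spin refinements of Reshetikhin--Turaev theories were constructed by Blanchet and Masbaum \cite{BM} and by Blanchet \cite{Bla}, and equivariant theories by Turaev \cite{Tur}. Freed, Scheimbauer and Teleman \cite{FST} obtain fully extended framed theories from the cobordism hypothesis by enlarging the 3-category of fusion (super)categories. The groups of orders $6$ and $24$ already appear in their work. Theorem \ref{C} gives the same count without assuming that a theory extends to points.

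The idea behind our construction is that a Reshetikhin--Turaev theory lives on the boundary of an invertible 4-dimensional theory. It is due to Walker \cite{Wal} and to Freed and Teleman (see \cite{FT}), and Ha\"ioun \cite{Hai} implemented it for once-extended oriented theories. The description of the values on oriented surfaces by factorisation homology appears in \cite{AKZ,BW}.

The new difficulty lies in dimension 3. For general $\xi$, a 3-manifold has no surgery presentation, and there is no ribbon calculus in which to evaluate one. We use instead the fact that the map assigned to a single handle lies in a one-dimensional space. This defines the value of a 3-manifold up to a scalar. Since that value can be zero, it does not by itself define an extension of the bordism category. We obtain the extension by removing a graph from the 3-manifold, so that both the graph neighbourhood and its complement have non-zero values.

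\subsection{The classification problem}

For internal and time-reversal symmetries and for fermionic theories, classifications of the shape of Theorem \ref{B} are predicted in the physics literature \cite{BBCW,BBCJW,ABK}; see also \cite{JF}. Schweigert and Woike \cite{SW} show that a once-extended oriented theory with a finite symmetry group determines a $G$-crossed category. We know of no previous classification of once-extended framed, spin, pin or unoriented theories.

The proofs in \cite{BDSV,Lim} compare two theories on a list of generating bordisms. We replace this with one structural statement: for a simple theory $Z$, the functor $\Sigma\mapsto Z(\partial\Sigma)$ on surfaces satisfies excision. It is therefore factorisation homology, and so is determined by its values on discs. Our proof that the circle category is rigid follows \cite{BDSV}.

\subsection{Overview of this paper}

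In \S\ref{s2} we describe the source and target, and define modular $\xi$-categories. In \S\ref{s3} we construct $RT_A$ on circles and surfaces. In \S\ref{s4} we extend it to 3-manifolds and prove Theorem \ref{A}. In \S\ref{s5} we prove Theorems \ref{B} and \ref{C}.

\subsection{Notations and conventions}

We work over $\C$. Manifolds are smooth and compact, and handlebodies may be non-orientable or disconnected. We write $\star$ for horizontal composition and $f^R$ for a right adjoint. A \emph{line} is an invertible object of $\V$, so it may be odd.

\section{The source and target bicategories}\label{s2}

\subsection{Bordisms with tangential structure}

A $\xi$-structure on a $d$-manifold is a lift to $\X$ of the classifying map of $T\oplus\mathbb R^{3-d}$. We regard $\Bord^\xi$ as a symmetric monoidal 2-fold Segal space \cite{Lur,CS,SP}. Its space in bidegree $(k,l)$ consists of grids of 2-morphisms with $k$ columns and $l$ rows. A functor to the bicategory $\T$ factors uniquely through the homotopy bicategory, so our $\xi$-theories are once-extended TQFTs in the usual sense. We write $\Cob^\xi$ for the part in bidegrees $(k,0)$, which is the $\infty$-category of closed 1-manifolds and surfaces.

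We use the following standard properties.
\begin{enumerate}
\item[(B1)] A decomposition of the underlying bordism of a morphism induces a decomposition of the morphism. A 2-morphism whose underlying bordism is a cylinder comes from a path of 1-morphisms, and is thus invertible.
\item[(B2)] Objects have duals and 1-morphisms have adjoints. The underlying surface of $f^R$ is that of $f$, reflected. The underlying manifold of the unit and of the counit is $f\times I$.
\item[(B3)] A basepoint of $\X$ makes every framed manifold a $\xi$-manifold. Every $\xi$-structure on a contractible manifold arises in this way, up to homotopy.
\end{enumerate}
Let $\mathbb S$ be the boundary of the standard framed 3-ball. Since $\pi_2O(3)=0$, a framed 2-disc is determined by its framed boundary, and every framed 2-sphere is isomorphic to $\mathbb S$.

\begin{thm}[{\cite{GMTW,SP}}]\label{thm:GMTW}
The geometric realisation of $\Bord^\xi$ is the infinite loop space of $b^\xi=\tau_{\ge0}\Sigma^2MT\xi$.
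\end{thm}

In particular, equivalence classes of invertible $\xi$-theories form the group $[b^\xi,\pic]$.

\begin{defn}
A \emph{handle} of index $0$, $1$, $2$ or $3$ is a 2-morphism $h$, between 1-morphisms with source $\emptyset$, whose underlying bordism is the 3-ball viewed respectively as
$$\emptyset\Rightarrow S^2,\qquad D^2\sqcup D^2\Rightarrow S^1\times I,\qquad S^1\times I\Rightarrow D^2\sqcup D^2,\qquad S^2\Rightarrow\emptyset.$$
A \emph{handle attachment} is a 2-morphism of the form $\id_{\Sigma^\circ}\star(\id\sqcup h)$.
\end{defn}

By Morse theory and (B1), every 2-morphism is a vertical composite of handle attachments and cylinders.

\begin{constr}\label{bend}
Let $M:f\Rightarrow g$ be a 2-morphism, where $f,g:S\to S'$. Dualising $S$ gives 1-morphisms $\hat f,\hat g:\emptyset\to S^\vee\sqcup S'$. Compose the unit of $\hat f$ with $M$ to obtain
$$\hat M:\ \id_\emptyset\Rightarrow\hat f^R\hat f\Rightarrow\hat f^R\hat g.$$
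After smoothing corners, $\hat M$ and $M$ have the same underlying manifold.
\end{constr}

\subsection{The target bicategory}

The bicategory $\T$ is symmetric monoidal under $\boxtimes:=\boxtimes_\V$. For $\V=\Vect$ it is the target used in \cite{Lim}. Its objects and its hom categories $\Fun(N,N')$ are enriched in $\V$, and we write $\uHom$ for the enriched hom. Colimits are taken in the bicategory of finitely cocomplete $\V$-module categories and right exact functors, in which $\T$ is full.

For $\V=\Vect$ we have $\pic=\Sigma^2H\C^\times$. For $\V=\sVect$ we have $\pic=\tau_{\ge0}\Sigma^2I_{\C^\times}$, where $I_{\C^\times}$ is the Pontryagin dual of the sphere spectrum; see \cite{Fre,FST}.

Let $R$ be a fusion category with finite semisimple module categories $N$ and $P$. Then $N\boxtimes_RP$ is finite semisimple, and each of its objects is a summand of an object in the image of $q:N\boxtimes P\to N\boxtimes_RP$ \cite{ENO,DSS}.

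\begin{lem}\label{lem:BC}
Let $u:N\to N'$ be an $R$-module functor, and let $q'$ be the projection for $N'$. Then the mate $q\circ(u^R\boxtimes\id)\Rightarrow(u\boxtimes_RP)^R\circ q'$ is invertible. In particular, if $a_1,a_2:N\boxtimes R\boxtimes P\to N\boxtimes P$ are the two actions, then the mate $a_2a_1^R\Rightarrow q^Rq$ is invertible.
\end{lem}
\begin{proof}
As $R$ is rigid, $u\dashv u^R$ is an adjunction of $R$-module functors \cite{DSS}. The projections form a pseudonatural transformation between the 2-functors $-\boxtimes P$ and $-\boxtimes_RP$ on $R$-modules, which gives the first claim. For the second, take $u$ to be the action $N\boxtimes R\to N$.
\end{proof}

Any non-zero $N\in\T$ is a Morita equivalence between $\End(N)$ and $\V$ \cite[\S7.12]{EGNO}. We call a module $N$ over an algebra $R$ in $\T$ \emph{invertible} if $N\ne0$ and $R\to\End(N)$ is an equivalence. If $R$ has an invertible module, then its invertible modules form a torsor over the 2-groupoid of invertible objects of $\T$.

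\subsection{Modular $\xi$-categories}

Let $\Surf^\xi$ be the slice of $\Cob^\xi$ under $\emptyset$. Taking complements identifies it with the $\infty$-category of $\xi$-surfaces and embeddings. A \emph{disc algebra} $A$ is a symmetric monoidal functor to $\T$ from the full subcategory on disjoint unions of discs. Its value $\B$ on the standard disc is a braided category, with $\V$ acting through its symmetric centre.

Equivalently, let $\X_2=\X\times_{BO(3)}BO(2)$. The group $O(2)$ acts on the 2-groupoid of such braided categories, and $A$ is a section of the associated bundle over $\X_2$; see \cite[\S5.4.2]{HA}.

Factorisation homology $\Sigma\mapsto\int_\Sigma A$ is the left Kan extension of $A$ to $\Surf^\xi$ \cite{AF,BBJ}. The embedding of the empty surface picks out an object $o_\Sigma\in\int_\Sigma A$. We need two properties.
\begin{enumerate}
\item[(F1)] Factorisation homology is symmetric monoidal and satisfies \emph{excision} \cite{AF}. That is, for a gluing $\Sigma=\Sigma_1\cup_{P\times I}\Sigma_2$ along a collar,
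$$\int_\Sigma A\simeq\int_{\Sigma_1}A\ \boxtimes_{\int_{P\times I}A}\int_{\Sigma_2}A.$$
\item[(F2)] For a closed 1-manifold $S$, stacking makes $R(S):=\int_{S\times I}A$ an algebra. For $\Sigma:S\to S'$, the category $\int_\Sigma A$ is an $(R(S'),R(S))$-bimodule pointed by $o_\Sigma$. By excision, these form a symmetric monoidal functor from $\Cob^\xi$ to the Morita category of algebras and pointed bimodules \cite[\S4.1]{Lur}, \cite{Sch}.
\end{enumerate}

\begin{defn}\label{def:modular}
A disc algebra $A$ is \emph{non-degenerate} if $\B$ is a fusion category and $\V$ is its whole symmetric centre. It is \emph{spherical} if the functor $\V\to\int_{\mathbb S}A$ given by $o_{\mathbb S}$ is an equivalence. A \emph{modular $\xi$-category} is a non-degenerate spherical disc algebra.
\end{defn}

Let $S_0$ be the boundary of the standard disc, so that $\B$ is an $R(S_0)$-module.

\begin{thm}\label{thm:inv}
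Suppose that $\B$ is a fusion category.
\begin{enumerate}
\item The category of $R(S_0)$-module endofunctors of $\B$ is the symmetric centre of $\B$ \cite{Fra,BJSS}.
\item If $A$ is non-degenerate, then $\B$ is an invertible $R(S_0)$-module, and the canonical functor from $\B\boxtimes\B^{\mathrm{rev}}$ to the $\V$-linear Drinfeld centre of $\B$ is an equivalence \cite{BJSS,Dec}.
\end{enumerate}
\end{thm}

The two conclusions in (2) are part of the invertibility of $\B$ in the Morita 4-category. This is proven in \cite{BJSS} for $\V=\Vect$ and in \cite{Dec} over a symmetric base.

\section{The construction on circles and surfaces}\label{s3}

In this section, $A$ is a non-degenerate disc algebra.

\begin{lem}\label{lem:bimod}
For every $\Sigma:S\to S'$, the bimodule $\int_\Sigma A$ is invertible.
\end{lem}
\begin{proof}
By (F2), it suffices to treat cylinders, discs and elementary saddle bordisms. Cylinders are invertible in $\Cob^\xi$. Discs are covered by (B3) and the first part of Theorem \ref{thm:inv}(2).

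A saddle bordism is the union of a product $J\times I$ and an octagon $Q$, where $J$ is $S$ with two arcs removed. Two sides of $Q$ lie in $S$, two lie in $S'$, and the other four are glued to $J\times I$. Trivialise the $\xi$-structure over $Q$. Then $\int_QA=\B$, with the two sides in $S$ acting by left and right multiplication. The commutant of this action is the $\V$-linear Drinfeld centre, and the two sides in $S'$ act through the canonical functor from $\B\boxtimes\B^{\mathrm{rev}}$. So $\int_QA$ is an invertible bimodule, by Theorem \ref{thm:inv}(2).

The remaining four sides make this a bimodule between algebras over $\B^{\boxtimes4}$. By excision, $\int_\Sigma A$ is obtained from it by applying $\int_{J\times I}A\boxtimes_{\B^{\boxtimes4}}-$. This base change respects composition of bimodules, so it preserves invertibility.
\end{proof}

\begin{lem}\label{lem:module}
For every closed 1-manifold $S$, the algebra $R(S)$ has an invertible module.
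\end{lem}
\begin{proof}
We may assume that $S$ is connected, and write $R=R(S)$. Cutting the annulus into two radial strips gives $R\simeq\B\boxtimes_{\B\boxtimes\B}\B$. So $R$ is finite semisimple, and each of its objects is a summand of an object in the image of a monoidal functor $\B\to R$. Hence $R$ is a multifusion category.

By Lemma \ref{lem:bimod} applied to $\emptyset\to S^\vee\sqcup S$, the algebra $R$ is invertible in the Morita category. Its $\V$-linear centre, which is the centraliser $\V'$ of $\V$ in the Drinfeld centre $\mathcal Z(R)$, is therefore $\V$. In particular $R$ is indecomposable. Let $u$ be a simple summand of its unit, and let $R_0=uRu$. This is a fusion category with $\mathcal Z(R_0)=\mathcal Z(R)$.

The functor $\V\to R_0$ is fully faithful. Indeed, the odd line cannot map to the unit, because any half-braiding on the unit has trivial self-braiding. By \cite[\S7.16, \S8.21]{EGNO},
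$$\mathrm{FPdim}(R_0)^2=\mathrm{FPdim}\,\mathcal Z(R_0)=\mathrm{FPdim}(\V)\,\mathrm{FPdim}(\V')=\mathrm{FPdim}(\V)^2.$$
Thus $R_0=\V$, and $Ru$ is an invertible module.
\end{proof}

\begin{defn}
A \emph{lift} of an object $S$ is an invertible $R(S)$-module $N$. A \emph{lift} of $\Sigma:S\to S'$ consists of lifts $N,N'$ of its ends and an equivalence of $R(S')$-modules
$$e:\int_\Sigma A\ \boxtimes_{R(S)}N\longrightarrow N'.$$
Lifts form a symmetric monoidal $\infty$-category $\Cob^\xi_A$. It is the pullback, along the functor (F2), of the groupoid of algebras equipped with a Morita equivalence to $\V$. Define a symmetric monoidal functor $RT_A:\Cob_A^\xi\to\T$ by
$$RT_A(S,N)=N,\qquad RT_A(\Sigma,e)=e(o_\Sigma\boxtimes-).$$
\end{defn}

We usually omit lifts from the notation. The source of a 1-morphism out of $\emptyset$ is given the lift $\V$. Lemmas \ref{lem:bimod} and \ref{lem:module} have the following immediate consequences.

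\begin{lem}\label{lem:lifts}
\leavevmode
\begin{enumerate}
\item A lift of either end of $\Sigma$ extends to a lift of $\Sigma$, uniquely up to contractible choice.
\item Two lifts of $\Sigma$ with the same ends differ by tensoring $e$ with a line.
\item A lift of $\Sigma$ induces an equivalence $\int_\Sigma A\simeq\Fun(N,N')$ sending $o_\Sigma$ to $RT_A(\Sigma)$.
\end{enumerate}
\end{lem}

\section{Functoriality of $RT_A$}\label{s4}

In this section, $A$ is a modular $\xi$-category. A \emph{lifted 2-morphism} is a 2-morphism $M:\Sigma\Rightarrow\Sigma'$ together with lifts of $\Sigma$ and $\Sigma'$ having the same ends. We first define the value of $M$ up to a scalar, and then construct the line which records the scalar.

\subsection{Values up to scalars}

\begin{lem}\label{lem:handle}
Let $h:f\Rightarrow g$ be a handle. Then $f$ and $g$ have lifts with the same ends, and for any such lifts
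$$\val h:=\uHom(RT_A(f),RT_A(g))$$
is a line. Its non-zero elements are split monomorphisms if $h$ has index $0$ or $1$, and split epimorphisms if $h$ has index $2$ or $3$.
\end{lem}
\begin{proof}
By (B3), we may assume that $h$ is framed. In indices $0$ and $3$ the sphere is isomorphic to $\mathbb S$, and the claim is sphericality.

In indices $1$ and $2$, the two 1-morphisms are a pair of discs $d_1\sqcup d_2$ and an annulus $a$, both from $\emptyset$ to $S_1\sqcup S_2$. Lift $d_i$ using $N_i=\int_{d_i}A\simeq\B$, so that $RT_A(d_i)=\one$. A lift of $a$ has target $N_1\boxtimes N_2\boxtimes E$ for some invertible $E\in\T$.

Choose a framed disc $c:S_2\to\emptyset$. Since $c\circ d_2\cong\mathbb S$, it has a lift from $N_2$ to $\V$ for which $RT_A(c)(\one)=\C$. By Lemma \ref{lem:lifts}(3), $\uEnd(RT_A(c))=\uEnd_\B(\one)=\C$. Hence $RT_A(c)\cong\uHom(\one,-)$.

Now $(\id\sqcup c)\circ a$ is a framed disc with the same boundary as $d_1$, so it is isomorphic to $d_1$. This gives $N_1\boxtimes E\simeq N_1$ as $R(S_1)$-modules, and so $E\simeq\V$. It also shows that $(\id\boxtimes\uHom(\one,-))(RT_A(a))$ is $\one$ tensored with a line. Therefore $\uHom(\one\boxtimes\one,RT_A(a))$ is a line, and by semisimplicity so is the hom in the other direction. The last claim holds because $\one\boxtimes\one$ is simple. Changing the lifts only tensors with invertible objects and lines.
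\end{proof}

A pair of handles of indices $i$ and $i+1$ which cancel inside a disc $d$ gives a map $RT_A(d)\to RT_A(d)$, defined up to a scalar.

\begin{lem}\label{lem:cancel}
This map is invertible.
\end{lem}
\begin{proof}
As $RT_A(d)$ is simple, it suffices to show that the map is non-zero. For $i=0$ it is a composite of split monomorphisms, and for $i=2$ of split epimorphisms.

For $i=1$ it has the form $RT_A(d)\xrightarrow{v}RT_A(T)\xrightarrow{\lambda}RT_A(d)$, where $T$ is a one-holed torus. Let $a\subset T$ be the annulus created by the 1-handle, and let $b\subset T$ be the attaching annulus of the 2-handle. They meet in a square $Q$, and $a\cup b$ is $T$ up to a collar.

By Lemmas \ref{lem:handle} and \ref{lem:lifts}(3), the image of $v$ is the image of an idempotent induced by a non-zero $p_a\in\End(o_a)$. Likewise, the kernel of $\lambda$ is the kernel of an idempotent induced by a non-zero $p_b\in\End(o_b)$. We must show that $p_bp_a\ne0$ in $\End(o_T)$.

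The inclusions give functors
$$u:\int_QA\to\int_bA,\quad q:\int_QA\to\int_aA,\quad u':\int_aA\to\int_TA,\quad q':\int_bA\to\int_TA.$$
The surfaces $a$ and $T$ are obtained from $Q$ and $b$ by attaching the same band. So $u'=u\boxtimes_{\B\boxtimes\B}\B$ by excision, and Lemma \ref{lem:BC} gives $qu^R\cong u'^Rq'$.

Let $\pi:\one\to u^Ru(\one)$ be the adjunct of $p_b$. It is non-zero, so it is a split monomorphism. The adjunct of $q'(p_b)\circ u'(p_a)$ is $q(\pi)\circ p_a$. This is non-zero, since $q(\pi)$ is a monomorphism.
\end{proof}

\begin{prop}\label{prop:span}
Let $M:\Sigma\Rightarrow\Sigma'$ be a 2-morphism.
\begin{enumerate}
\item For each lift of $\Sigma$, there is a lift of $\Sigma'$ with the same ends.
\item If $M$ is lifted, there is a canonical subobject $\val M\subseteq\uHom(RT_A(\Sigma),RT_A(\Sigma'))$ of dimension at most $1$. On handles it agrees with Lemma \ref{lem:handle}.
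\item If $M$ is a vertical composite, horizontal composite or disjoint union of lifted 2-morphisms $M_1$ and $M_2$, then the corresponding operation in $\T$ maps $\val{M_2}\otimes\val{M_1}$ onto $\val M$.
\item If the underlying manifold of $M$ is a handlebody, then $\val M\ne0$.
\end{enumerate}
\end{prop}
\begin{proof}
Decompose $M$ into cylinders and handle attachments. A cylinder comes from a path of 1-morphisms. Transporting a lift along this path gives a lift of the target and an isomorphism between the values of $RT_A$. For a handle attachment, we whisker the lifts and the line of Lemma \ref{lem:handle}. This proves (1). Let $\val M$ be spanned by the composite of the resulting maps. Changing the lift of an intermediate surface tensors two consecutive factors with mutually inverse lines, so it does not affect $\val M$.

By Cerf theory \cite{Cerf}, any two decompositions are related by three kinds of move. The first is an isotopy of the decomposition; this includes handle slides. It does not change $\val M$, because $RT_A$ is a functor on $\Cob^\xi_A$ and each $\val h$ is an entire hom space, so is preserved by every isomorphism. The second exchanges two handles with disjoint attaching regions. Here both orders give a whiskering of $\val h\otimes\val{h'}$. The third creates or removes a pair of handles which cancel inside a disc $d$. By Lemma \ref{lem:cancel} and $\uEnd(RT_A(d))=\C$, such a pair spans the same line as the cylinder on $d$. This proves (2).

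Decompositions can be stacked and whiskered, which gives (3). For (4), consider $\hat M$ from Construction \ref{bend}, lifting its other pieces by Lemma \ref{lem:lifts}(1) and part (1). It is built from the empty surface using handles of indices $0$ and $1$. So $\val{\hat M}$ is spanned by a split monomorphism out of $\C$, and is non-zero. By (3), $\val M\ne0$.
\end{proof}

\subsection{The anomaly line}

Let $M:\Sigma\Rightarrow\Sigma'$ be a lifted 2-morphism. A \emph{graph} in $M$ is a finite smoothly embedded graph $\Gamma$ which avoids the vertical boundary, and which meets $\Sigma\cup\Sigma'$ transversely in univalent vertices. It has a thin regular neighbourhood $\nu$, unique up to contractible choice. Let $C$ be the closure of the complement of $\nu$.

The neighbourhood $\nu$ meets $\Sigma$ and $\Sigma'$ in unions of discs $d:\emptyset\to P$ and $d':\emptyset\to P'$. Write $\Sigma=\Sigma^\circ\circ(\id\sqcup d)$ and $\Sigma'=\Sigma'^\circ\circ(\id\sqcup d')$, and regard the surface $\nu\cap C$ as a 1-morphism $w:P'\to P$. By (B1), we have 2-morphisms
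$$\nu:d\Rightarrow w\circ d',\qquad C:\Sigma^\circ\circ(\id\sqcup w)\Rightarrow\Sigma'^\circ,$$
and $M$ is their pasting
\begin{equation}\label{eq:paste}
\Sigma^\circ\circ(\id\sqcup d)\ \overset{\nu}{\Longrightarrow}\ \Sigma^\circ\circ(\id\sqcup wd')\ \overset{C}{\Longrightarrow}\ \Sigma'^\circ\circ(\id\sqcup d').
\end{equation}

Lift $d$ and $d'$ using $\int_dA$ and $\int_{d'}A$. The given lifts of $\Sigma$ and $\Sigma'$ then determine lifts of $\Sigma^\circ$ and $\Sigma'^\circ$. By Proposition \ref{prop:span}(1) applied to $\nu$, there is a compatible lift of $w$. Define
$$L_\Gamma(M):=\val C\otimes\val\nu.$$
This does not depend on the lift of $w$, since tensoring that lift with a line changes the two factors by mutually inverse lines. We have $\val\nu\ne0$ by Proposition \ref{prop:span}(4). Call $\Gamma$ \emph{good} if $\val C\ne0$, so that $L_\Gamma(M)$ is a line. This property is invariant under isotopy.

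Suppose that $M$ is the composite of a grid of lifted 2-morphisms $M_{ij}$. Call $\Gamma$ \emph{adapted} to the grid if it avoids the vertical walls, and meets the interior horizontal walls transversely and away from its vertices. It then restricts to graphs $\Gamma_{ij}$ in $M_{ij}$. The 2-morphism $C$ is a pasting of the $C_{ij}$, and $\nu$ is a pasting of the $\nu_{ij}$. Proposition \ref{prop:span}(3) therefore gives a surjection
\begin{equation}\label{eq:comp}
\bigotimes_{i,j}L_{\Gamma_{ij}}(M_{ij})\longrightarrow L_\Gamma(M).
\end{equation}
If $\Gamma$ is good, then every $\Gamma_{ij}$ is good and \eqref{eq:comp} is an isomorphism.

\begin{lem}\label{lem:good}
Every grid has a good adapted graph. It may be chosen disjoint from any finite collection of graphs.
\end{lem}
\begin{proof}
Triangulate $M$, and let $\Gamma$ be the dual 1-skeleton, including the edges which end on boundary triangles. Its complement is a regular neighbourhood of the 1-skeleton, so it is a handlebody. After we slide the endpoints off the vertical boundary, $\Gamma$ is good by Proposition \ref{prop:span}(4).

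Make $\Gamma$ transverse to the vertical walls, and add a row of identity 2-morphisms to the top of the grid. Push each intersection of $\Gamma$ with a vertical wall up that wall into the new row. Apply \eqref{eq:comp} to the vertical composite of $M$ with the new row. It shows that the part of $\Gamma$ remaining in $M$ is good, and this part avoids the vertical walls. The other conditions are achieved by a small isotopy, since two graphs in a 3-manifold are generically disjoint.
\end{proof}

\begin{prop}\label{prop:line}
Each lifted 2-morphism $M$ has a canonical line $L(M)$ and a surjection $\mathrm{ev}:L(M)\to\val M$, with the following properties.
\begin{enumerate}
\item The lines $L(M)$ form a local system on the space of lifted 2-morphisms.
\item For vertical composition, horizontal composition and disjoint union, there are isomorphisms $L(M_2)\otimes L(M_1)\cong L(M)$. They are associative, unital, compatible with one another and with the symmetry, and commute with $\mathrm{ev}$.
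\item Tensoring the lift of $\Sigma'$ with a line tensors $L(M)$ with the same line.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Gamma$ and $\Gamma'$ be disjoint graphs. Applying \eqref{eq:paste} to $\Gamma'$ inside the complement of $\Gamma$ gives a surjection $L_{\Gamma\sqcup\Gamma'}(M)\to L_\Gamma(M)$. It is an isomorphism if $\Gamma$ is good. So for disjoint good graphs we have isomorphisms
$$L_\Gamma(M)\cong L_{\Gamma\sqcup\Gamma'}(M)\cong L_{\Gamma'}(M).$$
For three pairwise disjoint good graphs, these satisfy the cocycle condition, because they are all induced from the line of the union of the three.

To compare two arbitrary good graphs, pass through a third which is disjoint from both. Any two choices for the third can be compared through a fourth which is disjoint from all of them, by Lemma \ref{lem:good}. So the result is independent of the choice, and it is transitive for the same reason. Let $L(M)$ be the resulting line, and let $\mathrm{ev}$ be given by \eqref{eq:paste}.

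A good graph stays good under a small deformation of $M$, which gives (1). Property (3) holds for each $L_\Gamma(M)$. For (2), use \eqref{eq:comp} with a good adapted graph. This commutes with adding a disjoint adapted graph, as both orders compute the same pasting in $\T$. By Lemma \ref{lem:good}, it is thus independent of the graph. Associativity and interchange follow from the corresponding laws in $\T$, on choosing a single good graph adapted to the whole grid. For disjoint unions and the symmetry, use a disjoint union of good graphs.

Finally, for $M=\id_\Sigma$, let $\Gamma$ consist of vertical arcs, at least one in each component. Then $C$ and $\nu$ are identity 2-morphisms on handlebodies, and $\id\otimes\id$ is a non-zero idempotent in $L(\id_\Sigma)$. As composition maps are isomorphisms, this idempotent is unique and is a unit. These units are compatible with the other operations by uniqueness.
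\end{proof}

\subsection{The extension and its anomaly}

Consider grids of 2-morphisms in which every object and 1-morphism has a lift. These form a symmetric monoidal 2-fold Segal space, obtained from $\Bord^\xi$ by pulling back along $\Cob_A^\xi\to\Cob^\xi$ in each horizontal level.

\begin{defn}
Let $\Bord_A^\xi$ consist of such grids together with a non-zero even element $\ell\in L(M)$ for each cell $M$. Compose these elements using Proposition \ref{prop:line}(2), and set $RT_A(M,\ell)=\mathrm{ev}(\ell)$.
\end{defn}

In each bidegree, the choice of the elements $\ell$ defines a covering space. So the identities in Proposition \ref{prop:line} are all the coherence that is needed for $\Bord^\xi_A$ to be a symmetric monoidal 2-fold Segal space. Since the 2-morphisms of $\T$ form sets, the same identities make $RT_A$ a symmetric monoidal functor. A \emph{splitting} is a symmetric monoidal section of the forgetful functor $\Bord^\xi_A\to\Bord^\xi$.

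\begin{thm}\label{thm:RT}
Let $A$ be a modular $\xi$-category.
\begin{enumerate}
\item $RT_A:\Bord^\xi_A\to\T$ is a symmetric monoidal functor.
\item There is a cofibre sequence of connective spectra
$$\pic\longrightarrow b^\xi_A\longrightarrow b^\xi\xrightarrow{\ \alpha_A\ }\Sigma\pic$$
such that $\Bord^\xi_A$ is the pullback of $\Omega^\infty b^\xi_A$ along $\Bord^\xi\to\Omega^\infty b^\xi$.
\item A splitting exists if and only if $\alpha_A=0$. If $s$ and $s'$ are splittings, then $RT_A\circ s'\simeq(RT_A\circ s)\boxtimes I$ for an invertible theory $I$.
\end{enumerate}
\end{thm}
\begin{proof}
We have shown (1). For (2), fix a grid and a lift of one of its objects. By Lemma \ref{lem:lifts}(1), this lift extends uniquely along one horizontal level. Given a cell $M$ and a lift of its source, consider pairs consisting of a lift of its target and an element $\ell$. By Proposition \ref{prop:span}(1), Lemma \ref{lem:lifts}(2) and Proposition \ref{prop:line}(3), these form the groupoid of trivialised lines, which is contractible.

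So the fibre of $\Bord^\xi_A$ over a grid restricts by an equivalence to the fibre over any of its objects. A map of bisimplicial spaces with this property is the pullback of its geometric realisation, by \cite[Proposition 1.6]{Seg} applied in each direction. The fibres are non-empty by Lemma \ref{lem:module}, and the fibre over $\emptyset$ is $\Omega^\infty\pic$. By Theorem \ref{thm:GMTW}, the realisation of $\Bord^\xi_A$ is thus an extension of one grouplike $E_\infty$-space by another. It is therefore grouplike, and we let $b^\xi_A$ be its spectrum.

By (2), splittings are the same as sections of $b_A^\xi\to b^\xi$. These exist exactly when $\alpha_A=0$, and any two differ by a map $b^\xi\to\pic$. Since $RT_A$ is monoidal and restricts over $\emptyset$ to the inclusion of the invertible objects of $\T$, we obtain (3).
\end{proof}

\begin{prop}\label{prop:super}
For $\V=\sVect$, we have $[b^\xi,\pic]=\Hom(\pi_0MT\xi,\C^\times)$. Moreover, $\alpha_A$ vanishes if and only if the character $\pi_1MT\xi\to\C^\times$ which it induces on $\pi_3$ is trivial.
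\end{prop}
\begin{proof}
As $b^\xi$ is connective, $[b^\xi,\pic]=[b^\xi,\Sigma^2I_{\C^\times}]=\Hom(\pi_2b^\xi,\C^\times)$. The fibre of $\Sigma\pic\to\Sigma^3I_{\C^\times}$ has homotopy only in negative degrees. So $[b^\xi,\Sigma\pic]$ injects into $\Hom(\pi_3b^\xi,\C^\times)$.
\end{proof}

\section{The classification of $\xi$-theories}\label{s5}

\subsection{Excision}

Let $Z$ be a simple $\xi$-theory. It induces a symmetric monoidal functor
$$E_Z:\Surf^\xi\to\T,\qquad \Sigma\mapsto Z(\partial\Sigma),$$
which sends an embedding to the value of $Z$ on its complement. Let $A_Z$ be the restriction of $E_Z$ to discs. Its underlying braided category is $\B=Z(S_0)$.

\begin{lem}\label{lem:ball}
Let $M:f\Rightarrow g$ be a 2-morphism whose underlying manifold is a 3-ball. Then $\uHom(Z(f),Z(g))$ is one-dimensional and is spanned by $Z(M)$.
\end{lem}
\begin{proof}
Duality and adjunction give an isomorphism $\uHom(Z(f),Z(g))\cong Z(\hat f^R\hat g)$ which sends $Z(M)$ to $Z(\hat M)$. By (B3), $\hat M$ is isomorphic to the standard ball $D^3:\emptyset\Rightarrow\mathbb S$. So the hom space is $Z(\mathbb S)=\C$. Taking $M$ to be the identity of the standard disc shows that $Z(D^3)$ corresponds to the unit of a one-dimensional algebra. Hence $Z(D^3)\ne0$.
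\end{proof}

In particular, $\uEnd_\B(\one)=\C$. It also follows that $Z$ sends a handle of index $2$ to a non-zero map onto a simple object. So it sends every 2-handle attachment to a split epimorphism.

\begin{lem}\label{lem:saddles}
Let $W_1$ and $W_2$ be traces of band attachments along disjoint parts of a 1-manifold. Then the mate $W_2W_1^R\Rightarrow W_1^RW_2$ of the isomorphism $W_1W_2\cong W_2W_1$ is invertible in $\Bord^\xi$.
\end{lem}
\begin{proof}
The mate is the composite
$$W_2W_1^R\Rightarrow W_1^RW_1W_2W_1^R\cong W_1^RW_2W_1W_1^R\Rightarrow W_1^RW_2.$$
For each band of $W_1$, the unit attaches a 1-handle and the counit attaches a 2-handle. These lie away from the bands of $W_2$, and they cancel just as in the triangle identity for $W_1$. The underlying bordism is thus a cylinder, and (B1) applies.
\end{proof}

\begin{lem}
$\B$ is a fusion category.
\end{lem}
\begin{proof}
The tensor product $m:\B\boxtimes\B\to\B$ is the value of a band attachment, and the associator exchanges two bands. By Lemma \ref{lem:saddles}, $m\dashv m^R$ is an adjunction of $\B$-bimodule functors. For $x\in\B$, the functor $x\otimes-$ has right adjoint $(\uHom(x,-)\boxtimes\id)\circ m^R$, and this is then an adjunction of right $\B$-module functors. Right module endofunctors of $\B$ are given by objects of $\B$, so $x$ has a dual. The dual on the other side is obtained in the same way.
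\end{proof}

\begin{prop}\label{prop:excision}
The canonical map $\iota_\Sigma:\int_\Sigma A_Z\to Z(\partial\Sigma)$ is an equivalence for every $\xi$-surface $\Sigma$.
\end{prop}
\begin{proof}
Every surface is obtained from discs by attaching bands and then capping off boundary circles. By (F1), it suffices to show that $E_Z$ satisfies excision for these two kinds of gluing.

Let $\Sigma=\Sigma_1\cup_{P\times I}\Sigma_2$, where $P$ is a pair of intervals. Put $N_i=E_Z(\Sigma_i)$ and $R=E_Z(P\times I)$, which is a fusion category. Let $F:N_1\boxtimes N_2\to E_Z(\Sigma)$ be induced by the inclusion. It factors as $\bar Fq$ through $N_1\boxtimes_RN_2$, and we must show that $\bar F$ is an equivalence.

The actions $a_1,a_2:N_1\boxtimes R\boxtimes N_2\to N_1\boxtimes N_2$ are the values of disjoint band attachments on the boundary of $\Sigma_1\sqcup(P\times I)\sqcup\Sigma_2$. The isomorphism $Fa_1\cong Fa_2$ exchanges these attachments. By Lemma \ref{lem:saddles}, its mate
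$$a_2a_1^R\Rightarrow q^Rq\Rightarrow F^RF$$
is invertible. The first arrow is invertible by Lemma \ref{lem:BC}, hence so is the second. Thus $\bar F$ is fully faithful on the image of $q$, and therefore on all of $N_1\boxtimes_RN_2$.

Next, $F$ is the value of two band attachments, so its counit $FF^R\Rightarrow\id$ is the value of two 2-handle attachments. The counit is therefore a split epimorphism. Every object of $E_Z(\Sigma)$ is thus a summand of one in the image of $\bar F$, and $\bar F$ is an equivalence.

Finally, suppose that $\Sigma$ is obtained by gluing a disc to $\Sigma_1$ along a circle $S$. Put $N=Z(S)\simeq\B$. The annulus is a coevaluation for $S$, so $E_Z(S\times I)=\End(N)$ as an algebra. The excision map is
$$(Z(\partial\Sigma)\boxtimes N^\vee)\boxtimes_{\End(N)}N\to Z(\partial\Sigma),$$
which is an equivalence since $N\ne0$.
\end{proof}

\subsection{The classification}

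\begin{thm}\label{thm:classify}
\leavevmode
\begin{enumerate}
\item If $Z$ is a simple $\xi$-theory, then $A_Z$ is modular, and $Z\simeq RT_{A_Z}\circ s$ for a splitting $s$.
\item If $A$ is modular and $s$ is a splitting of $\Bord^\xi_A$, then $RT_A\circ s$ is a simple $\xi$-theory with disc algebra equivalent to $A$.
\item The map $Z\mapsto A_Z$ induces a bijection from simple $\xi$-theories, up to equivalence and tensoring with invertible theories, to equivalence classes of modular $\xi$-categories with vanishing anomaly.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Write $A=A_Z$. By Proposition \ref{prop:excision}, $R(S_0)\to\End(\B)$ is an equivalence. So the $R(S_0)$-module endofunctors of $\B$ form the category $\V$, and $A$ is non-degenerate by Theorem \ref{thm:inv}(1). The equivalence $\iota_{\mathbb S}:\int_{\mathbb S}A\to\V$ sends $o_{\mathbb S}$ to $Z(\mathbb S)=\C$, so $A$ is spherical.

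Under the monoidal natural equivalence $\iota$, the functor (F2) becomes
$$S\mapsto\End(Z(S)),\qquad(\Sigma:S\to S')\mapsto\Fun(Z(S),Z(S')),$$
with the bimodule pointed by $Z(\Sigma)$. Each $Z(S)$ is non-zero, since $R(S)\neq0$ by Lemma \ref{lem:module}. Taking $N=Z(S)$, and taking $e$ to be evaluation, therefore defines a symmetric monoidal section $s$ of $\Cob^\xi_A\to\Cob^\xi$. It satisfies $RT_A\circ s\simeq Z$ on $\Cob^\xi$.

By Lemma \ref{lem:ball}, $Z(h)$ spans $\val h$ for each handle $h$. So $Z(M)$ spans $\val M$ for each $M$. For a good graph $\Gamma$ in $M$, put
$$\ell(M)=Z(C)\otimes Z(\nu)\in L_\Gamma(M).$$
This element is non-zero and even. All the isomorphisms in Proposition \ref{prop:line} are given by pasting, which $Z$ preserves. So $\ell(M)$ is independent of $\Gamma$, and it is compatible with composition, units and disjoint union. Hence $M\mapsto(M,\ell(M))$ extends $s$ to a splitting, and $\mathrm{ev}(\ell(M))=Z(M)$.

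(2) Put $Z=RT_A\circ s$. For $\Sigma:\emptyset\to S$, the splitting provides an equivalence $e_\Sigma:\int_\Sigma A\to Z(S)$. For $W:S\to S'$, the embedding $\Sigma\subset W\circ\Sigma$ induces the functor $x\mapsto o_W\boxtimes x$ on factorisation homology. Functoriality of $s$ gives
$$e_{W\circ\Sigma}(o_W\boxtimes x)\cong e_W(o_W\boxtimes e_\Sigma(x))=Z(W)(e_\Sigma(x)).$$
So the $e_\Sigma$ form a monoidal natural equivalence from factorisation homology to $E_Z$. Restricting to discs gives $A\simeq A_Z$. By sphericality, $Z(\mathbb S)$ is a line. It is even, since $\mathrm{ev}$ is an isomorphism for the ball, so $Z(D^3)$ is a non-zero even vector.

(3) An invertible theory has trivial disc algebra, so tensoring with it does not change $A_Z$. The claim now follows from (1), (2) and Theorem \ref{thm:RT}(3).
\end{proof}

\subsection{Framed, spin, oriented and unoriented theories}

It remains to make Definition \ref{def:modular} explicit. Write $c$ for the braiding, and put $c^2_{x,y}=c_{y,x}c_{x,y}$.

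For framings, $\X_2=O(3)/O(2)=S^2$, with its tangent bundle. The clutching function of this bundle has degree $\pm2$. A full rotation acts on $\B$ as the identity functor with monoidal structure $c^2$. A framed disc algebra is therefore a braided category $\B$ with a $\V$-linear natural automorphism $\vartheta$ of the identity such that
\begin{equation}\label{eq:theta}
\vartheta_{x\otimes y}=(c^2_{x,y})^2\circ(\vartheta_x\otimes\vartheta_y).
\end{equation}
There are no further data, because braided categories form a 2-groupoid.

In a rigid braided category, the equation
$$(\vartheta^{\mathrm{can}}_x\otimes\id)\circ c^2_{x,x^*}\circ\mathrm{coev}_x=\mathrm{coev}_x$$
defines a canonical solution of \eqref{eq:theta}. This is the double twist coming from the two Drinfeld isomorphisms; see \cite[\S\S8.9--8.10]{EGNO}. For any $\xi$, a disc algebra restricts to a framed one by (B3), and sphericality depends only on this restriction.

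\begin{lem}\label{lem:spherical}
A non-degenerate disc algebra is spherical if and only if $\vartheta=\vartheta^{\mathrm{can}}$.
\end{lem}
\begin{proof}
The Gauss map identifies $\mathbb S$ with $S^2=O(3)/O(2)$. So $\mathbb S$ consists of two standard discs carrying $\B$, glued along the equator by means of $\vartheta$. Let $F:\B\to\int_{\mathbb S}A$ be induced by the first disc. A loop in which $x$ encircles $y$ can be deformed to run along the equator, and then contracted across the second disc. This gives the sphere braid relation
\begin{equation}\label{eq:sphere}
F\big((\vartheta_x\otimes\id_y)\circ c^2_{x,y}\big)=\id.
\end{equation}

By Lemma \ref{lem:lifts}(3) for the second disc, $\uEnd(F)=\C$. So there is a simple object $a$ with $F(a)\ne0$, and it is unique up to tensoring with a line. Non-zero morphisms out of $a$ are split monomorphisms, so $F$ is faithful on morphisms out of $a$. Taking $y=x^*\otimes a$ in \eqref{eq:sphere}, we obtain
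\begin{equation}\label{eq:a}
(\vartheta_x\otimes\id)\circ c^2_{x,x^*\otimes a}\circ(\mathrm{coev}_x\otimes\id_a)=\mathrm{coev}_x\otimes\id_a.
\end{equation}
If $A$ is spherical, we may take $a=\one$, and then \eqref{eq:a} says that $\vartheta=\vartheta^{\mathrm{can}}$.

Conversely, suppose that $\vartheta=\vartheta^{\mathrm{can}}$. Expanding $c^2_{x,x^*\otimes a}$ by the hexagon identities, \eqref{eq:a} says that $\id_{x^*}\otimes c^2_{x,a}$ fixes $(c_{x,x^*}\circ\mathrm{coev}_x)\otimes\id_a$. Since $c_{x,x^*}\circ\mathrm{coev}_x$ is again a coevaluation, $c^2_{x,a}=\id$ for all $x$. By non-degeneracy, $a$ is a line. Hence $F\cong\uHom(\one,-)\otimes o_{\mathbb S}$ and $\uEnd(o_{\mathbb S})=\C$. So $\V\to\int_{\mathbb S}A$ is fully faithful. Its target is invertible by Lemma \ref{lem:bimod}, and so is indecomposable. The functor is thus an equivalence.
\end{proof}

\begin{prop}\label{prop:examples}
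Let $\mathcal N$ be the 2-groupoid of braided fusion categories with symmetric centre identified with $\V$. Let $\mathcal N^{\mathrm{rib}}$ be the 2-groupoid of such categories with a $\V$-linear ribbon structure. The 2-groupoid of modular $\xi$-categories is as follows.
\begin{enumerate}
\item For framings and for spin structures, it is $\mathcal N$.
\item For orientations, it is $\mathcal N^{\mathrm{rib}}$.
\item For $\X=BO(3)$, respectively $\X=B\mathrm{Pin}^\pm(3)$, it consists of the homotopy fixed points of an action of $\Z/2$ on $\mathcal N^{\mathrm{rib}}$, respectively $\mathcal N$. The generator acts by reversing the braiding and inverting the twist. We call such a fixed point a \emph{time-reversal symmetry}.
\item For $\X\times BG$, it consists of the modular categories for $\X$ equipped with an action of $G$.
\end{enumerate}
\end{prop}
\begin{proof}
The framed case is Lemma \ref{lem:spherical}. For spin structures, $\X_2=B\mathrm{Spin}(2)$ is obtained from $S^2$ by attaching cells of dimension at least $4$. A bundle of 2-groupoids has the same sections over both spaces, which proves (1).

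For orientations, a disc algebra is a braided category with a balancing $\theta$, and $\vartheta=\theta^2$. We have $c^2_{x,x^*}\circ\mathrm{coev}_x=(\theta_x^{-1}\otimes\theta_{x^*}^{-1})\circ\mathrm{coev}_x$. So $\vartheta=\vartheta^{\mathrm{can}}$ exactly when $\theta_{x^*}=\theta_x^*$, which proves (2).

In (3), $\X_2$ fibres over $B\Z/2$ with fibre $BSO(2)$ or $B\mathrm{Spin}(2)$, and the generator acts by reflecting the disc. In (4), $\X_2$ is replaced by $\X_2\times BG$. In both cases, we first take sections along the fibres.
\end{proof}

\begin{thm}\label{thm:framed}
Let $\B$ be a braided fusion category with symmetric centre $\V$. The number of equivalence classes of simple framed theories $Z$ with $Z(S_0)\simeq\B$ is $6$ for $\V=\Vect$ and $24$ for $\V=\sVect$. They are distinguished by their values on $S^3$ with the Lie framing.
\end{thm}
\begin{proof}
Let $\mathbf S$ be the sphere spectrum. Here $MT\xi=\Sigma^{-3}\mathbf S$, so $b^\xi=\Sigma^{-1}\tau_{\ge1}\mathbf S$. The Lie-framed $S^3$ generates $\pi_3\mathbf S=\Z/24$, and $\pi_4\mathbf S=0$.

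For $\V=\sVect$, Proposition \ref{prop:super} shows that every anomaly vanishes. It also shows that there are $24$ invertible theories, distinguished by their values on $S^3$.

For $\V=\Vect$, the cofibre sequence $\tau_{\ge1}\mathbf S\to\mathbf S\to H\Z$ gives $H_j(b^\xi)=H_{j+2}(H\Z)$ for $j\ge0$. We have $H_4(H\Z)=\Z/6$ and $H_5(H\Z)=0$ \cite{EM}. Therefore
$$[b^\xi,\Sigma\pic]=H^3(b^\xi;\C^\times)=0,\qquad[b^\xi,\pic]=H^2(b^\xi;\C^\times)\cong\Z/6.$$
The Hurewicz map $\pi_3\mathbf S\to H_4(H\Z)$ is surjective, since the generator is detected by $\mathrm{Sq}^4$ at the prime $2$ and by $P^1$ at the prime $3$. So the six invertible theories are again distinguished by their values on $S^3$.

By Theorem \ref{thm:classify} and Proposition \ref{prop:examples}(1), the theories with $Z(S_0)\simeq\B$ form a single non-empty orbit under the invertible theories. The sphere $S^3$ is the composite of a 0-handle and a 3-handle, so $Z(S^3)\ne0$ by Lemma \ref{lem:ball}. The value on $S^3$ therefore distinguishes the theories $Z\boxtimes I$, and the orbit is free.
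\end{proof}

\end{document}
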